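# Twisted Alexander polynomials on character varieties: all alternating knots, and a counterexample to the Dunfield–Friedl–Jackson genus conjecture

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $K\subset S^3$ be a knot with exterior $E(K)$, group $\pi_K$, meridian $\mu$, genus $g(K)$ and Alexander polynomial $\Delta_K$. Let $X(K)$ be its $SL_2(\mathbb C)$-character variety. Write $X^{\rm irr}(K)$ for the closure of the set of irreducible characters, and $X^{\rm nab}(K)$ for the set of characters of nonabelian representations. Let $\chi_\lambda$ be the abelian character with $\chi_\lambda(\mu)=\lambda+\lambda^{-1}$.

The symmetrized twisted Alexander polynomial of a character $\chi$ is denoted $\mathcal T_K^\chi(t)$. Degree means the span of the exponents, with $\deg 0=-\infty$. A character is *monic* if the leading coefficient of $\mathcal T_K^\chi$ is $1$. For a fibered knot, every nonabelian character is monic of degree $4g(K)-2$ [GKM, FK1].

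### Previous results

Kim and Morifuji [KM] proved that for a 2-bridge knot, $X^{\rm nab}(K)$ has a curve component with two properties. All but finitely many of its characters have degree $4g(K)-2$. If $K$ is not fibered, only finitely many are monic. They conjectured that every nonfibered knot has a curve component with finitely many monic characters [KM, Conjecture 6.4].

Kim, Kitayama and Morifuji [KKM] extended these conclusions to other knots whose genus or nonfiberedness is detected by $\Delta_K$. They require that $\Delta_K$ have a simple root, or that $K$ be small and satisfy a signature or epimorphism hypothesis. (A knot is *small* if $E(K)$ contains no closed essential surface.) The recent paper [KM2] bounds the number of monic characters on a curve component, assuming that it contains a nonmonic one.

The hypotheses in [KKM] serve to deform some $\chi_\lambda$ into irreducible characters. Such deformations are known at simple roots of $\Delta_K$ [FrK, HPS], at jumps of the signature function [He, HK], and at roots of odd order on the unit circle [Li]. See [HP, Question 1.1] for the general question and further partial results.

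For a hyperbolic knot, a *canonical component* of $X(K)$ is one that contains the character of a lift of the holonomy representation. It is a curve. Dunfield, Friedl and Jackson [DFJ] conjectured that the holonomy character detects genus and fiberedness. They also stated the weaker conjecture that the conclusions of the Kim–Morifuji theorem always hold on the canonical component. They verified both numerically for all hyperbolic knots with at most 15 crossings. Agol and Dunfield [AD] proved the genus statement for libroid knots, a class that contains the 2-bridge knots.

### New results

We first solve the deformation problem for all knots and all roots.

**Theorem A.** *For every knot $K$, the character $\chi_\lambda$ is a limit of irreducible characters if and only if $\Delta_K(\lambda^2)=0$. Equivalently, $X^{\rm nab}(K)=X^{\rm irr}(K)$.*

This gives the following extension of the Kim–Morifuji theorem.

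**Theorem B.** *Let $K$ be any knot with $\Delta_K\ne1$, and let $\Delta_K(\lambda^2)=0$. There is an irreducible curve $C\subset X(K)$ through $\chi_\lambda$, all but finitely many of whose points are irreducible characters, with the following properties.*

1. *If the leading coefficient of $\Delta_K$ is not $\pm1$, then $C$ contains only finitely many monic characters.*
2. *If $\deg\Delta_K=2g(K)$, then $\deg\mathcal T_K^\chi=4g(K)-2$ for all but finitely many $\chi\in C$.*
3. *If $K$ is small, then $C$ is a component of $X^{\rm nab}(K)$.*

*In particular, for every nontrivial alternating knot, all but finitely many points of $C$ detect the genus, and $K$ is fibered if and only if infinitely many points of $C$ are monic.*

Since 2-bridge knots are small and alternating, Theorem B contains the main theorem of [KM]. It needs none of the simple-root, signature or epimorphism hypotheses of [KKM].

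The conjectured extension to canonical components, on the other hand, is false.

**Theorem C.** *For every $r>0$ there is a hyperbolic knot $K\subset S^3$ such that*
$$\deg\mathcal T_K^\chi\le 4g(K)-2-r$$
*for every $\chi$ on a canonical component, including the holonomy character. Hence the genus statements of both Dunfield–Friedl–Jackson conjectures are false.*

Finally, the Kim–Morifuji conjecture has to be formulated with curves, as in Theorem B, rather than with curve components.

**Proposition D.** *The untwisted Whitehead double of the trefoil is not fibered, and its variety $X^{\rm nab}$ has no curve component. Hence [KM, Conjecture 6.4] is false as stated.*

We do not settle the fibering half of the Dunfield–Friedl–Jackson conjecture, nor whether every nonfibered knot has a nonmonic character.

### Standard facts

**(F1)** On each component of $X^{\rm irr}(K)$, $\mathcal T_K^\chi$ is a symmetric Laurent polynomial whose coefficients are regular functions of $\chi$. Its degree is at most $4g(K)-2$ [DFJ, FK1].

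**(F2)** With $\Delta_K$ symmetrized, $\mathcal T_K^{\chi_\lambda}(t)=\Delta_K(\lambda t)\Delta_K(\lambda^{-1}t)/(t-\lambda-\lambda^{-1}+t^{-1})$ [DFJ, §2].

**(F3)** A nonabelian upper triangular representation in which $\mu$ has diagonal $(\lambda,\lambda^{-1})$ exists if and only if $\Delta_K(\lambda^2)=0$ (Burde, de Rham). Every reducible character in $X^{\rm irr}(K)$ comes from such a representation. See [CCGLS, §6].

**(F4)** If $K$ is small, every component of $X(K)$ is a curve [CCGLS, §2.4].

## 2. Proofs of Theorems A and B

### 2.1 A bifurcation lemma

Consider holomorphic germs at $(\lambda_0,0,0)$ in variables $(\lambda,u,v)\in\mathbb C\times\mathbb C^d\times\mathbb C^d$. A germ $f$ has *weight* $k$ if $f(\lambda,\zeta u,\zeta^{-1}v)=\zeta^kf(\lambda,u,v)$ whenever $|\zeta|=1$. A dot denotes the standard bilinear product.

**Lemma 2.1.** *Let $F,G$ be $\mathbb C^d$-valued germs of weights $1$ and $-1$ with $v\cdot F=u\cdot G$. Suppose that $\delta(\lambda)=\det\frac{\partial F}{\partial u}(\lambda,0,0)$ has an isolated zero at $\lambda_0$. Then $F=G=0$ has solutions arbitrarily close to $(\lambda_0,0,0)$ with $u\ne0$ and $v\neq0$.*

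*Proof.* Expand $F=\sum_{k\geq0} F^k$ and $G=\sum_{k\geq0} G^k$, where $F^k$ and $G^k$ have bidegrees $(k+1,k)$ and $(k,k+1)$ in $(u,v)$. Put $f^k=v\cdot F^k=u\cdot G^k$. Define a $d\times d$ matrix $P$ by
$$P_{ij}=\sum_{k\ge0}\left[\frac1{k+1}\Big(\frac{\partial F^k_i}{\partial u_j}+\frac{\partial G^k_j}{\partial v_i}\Big)-\frac1{(k+1)^2}\frac{\partial^2f^k}{\partial v_i\partial u_j}\right].$$
This series converges absolutely near $(\lambda_0,0,0)$. We have $\sum_ju_j\,\partial G^k_j/\partial v_i=\partial f^k/\partial v_i$ and $\sum_iv_i\,\partial F^k_i/\partial u_j=\partial f^k/\partial u_j$. Euler's identity therefore gives
$$F=Pu,\qquad G=P^Tv.$$

Each monomial of $P$ has the same degree in $u$ as in $v$, so it can be written as a monomial in the entries of $Z=uv^T$. Choose one such expression for each monomial. This gives a convergent series $\widehat P(\lambda,Z)$ in $\lambda-\lambda_0$ and an arbitrary small matrix $Z$, with $P=\widehat P(\lambda,uv^T)$. Note that $\det\widehat P(\lambda,0)=\delta(\lambda)$.

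Let $\Lambda$ be the set of pairs $(Z,Q)$ of $d\times d$ matrices for which there are nonzero vectors $a,b$ with
$$Qa=0,\qquad Q^Tb=0,\qquad Z\in\mathbb C\,ab^T.$$
This is the conormal variety of the matrices of rank at most one. The quadruples $([a],[b],Z,Q)$ form a vector bundle of rank $(d-1)^2+1$ over $\mathbb P^{d-1}\times\mathbb P^{d-1}$. Its projection to the pairs $(Z,Q)$ is proper, and is injective where $Z\ne0$. So $\Lambda$ is a closed irreducible variety of dimension $2(d-1)+(d-1)^2+1=d^2$.

In $\mathbb C\times\Lambda$, which has dimension $d^2+1$, impose the $d^2$ equations $Q=\widehat P(\lambda,Z)$. The solution set contains $(\lambda_0,0,\widehat P(\lambda_0,0))$, so it has dimension at least one there. A nearby solution with $Z=0$ has $\delta(\lambda)=\det Q=0$, so it is this same point. Hence there are solutions arbitrarily close to it with $Z\ne0$.

For such a solution write $Z=uv^T$ with $\|u\|=\|v\|$. Then $u$ and $v$ are small and nonzero, $F=Qu=0$, and $G=Q^Tv=0$. ∎

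### 2.2 Proof of Theorem A

Necessity is (F3). Conversely, suppose $\Delta_K(\lambda_0^2)=0$. Then $\lambda_0^2\neq1$. Write $K$ as the closure of an $n$-braid $\beta$. After a stabilization if necessary, $\lambda_0^{2n}\ne1$.

Representations of $\pi_K$ correspond to tuples $(x_1,\dots,x_n)\in SL_2(\mathbb C)^n$ fixed by the Artin action of $\beta$. This action preserves $\Pi=x_1\cdots x_n$ and commutes with simultaneous conjugation.

**A slice.** Take $\lambda$ near $\lambda_0$ and put $t=\lambda^2$. Parametrize the tuples of matrices of trace $\lambda+\lambda^{-1}$ near $\operatorname{diag}(\lambda,\lambda^{-1})$ by
$$x_i=\begin{pmatrix}\lambda+e_i&\lambda^{-2i}p_i\\ \lambda^{2i}q_i&\lambda^{-1}-e_i\end{pmatrix},\qquad e_i=\frac{\lambda p_iq_i}{1-t}+O(4).$$
Here $O(k)$ denotes terms of order at least $k$ in the $p_i,q_i$. Diagonal conjugation gives a circle action for which $p_i$ has weight $1$ and $q_i$ has weight $-1$. Multiplying out,
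$$\Pi_{12}=\lambda^{-n-1}\sum p_i+O(3),\qquad \Pi_{21}=\lambda^{n+1}\sum q_i+O(3),$$
$$\Pi_{11}=\lambda^n\big(1+\mathcal B(p,q)\big)+O(4),\qquad \mathcal B(p,q)=\sum_jq_j\Big(\frac{p_j}{1-t}+\sum_{i<j}p_i\Big).$$
So the set $\Sigma$ on which $\Pi$ is diagonal is a smooth germ, invariant under $\beta$ and the circle. It has coordinates $\lambda$, $p=(p_1,\dots,p_{n-1})$ and $q=(q_1,\dots,q_{n-1})$.

The form $\mathcal B$ pairs the hyperplanes $\sum_{i=1}^n p_i=0$ and $\sum_{i=1}^n q_i=0$ nondegenerately. Indeed, for a vector in its kernel, $p_j/(1-t)+\sum_{i<j}p_i$ is independent of $j$. This gives $p_{j+1}=tp_j$. Then $\sum p_i=0$ and $t^n\ne1$ force all $p_i=0$.

**Coordinates.** The function $\Pi_{11}-\lambda^n$ on $\Sigma$ has weight $0$ and vanishes at $p=q=0$. So it equals $q\cdot u$ for some $\mathbb C^{n-1}$-valued germ $u$ of weight $1$. By the nondegeneracy of $\mathcal B$, $(\lambda,u,q)$ are coordinates on $\Sigma$.

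Put $u'=u\circ\beta$ and $v=q\circ\beta$. The derivative of $\beta$ is invertible and preserves weights, so $(\lambda,u,v)$ are also coordinates. Since $\beta$ preserves $\Pi$, we have $v\cdot u'=q\cdot u$. Therefore
$$F=u'-u,\qquad G=q-v$$
have weights $1$ and $-1$ and satisfy $v\cdot F=u\cdot G$. Their common zeros are the fixed points of $\beta$ on $\Sigma$.

**The determinant.** The locus $v=0$ is the common zero set of all germs of weight $-1$, so it consists of the upper triangular tuples in $\Sigma$. These form the hyperplane $\sum p_i=0$, on which $\beta$ acts linearly. Thus $\delta(\lambda)=0$ exactly when $\beta$ fixes a nonzero vector of this hyperplane.

Such a vector is a nonabelian upper triangular representation, since $\Pi$ is diagonal with distinct eigenvalues and some $x_i$ is not diagonal. Conversely, a nonabelian upper triangular representation with diagonal $(\lambda,\lambda^{-1})$ can be conjugated by a unipotent matrix to make $\Pi$ diagonal. By (F3), $\delta(\lambda)=0$ if and only if $\Delta_K(\lambda^2)=0$. So $\lambda_0$ is an isolated zero of $\delta$.

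Lemma 2.1 now gives representations with $u\ne0$ and $v\ne0$ that converge to the diagonal one. They are neither upper nor lower triangular. The only lines invariant under $\Pi$ are the coordinate axes, so these representations are irreducible. ∎

### 2.3 Proof of Theorem B

By Theorem A, $\chi_\lambda$ lies on a component of $X^{\rm irr}(K)$. Any two points of an irreducible variety lie on an irreducible curve. Let $C$ be such a curve in this component, through $\chi_\lambda$ and an irreducible character. Reducibility is a closed condition, so $C$ has finitely many reducible points. Part (3) follows from (F4).

The rest follows the argument of [KM]. Let $c$ be the leading coefficient of $\Delta_K$. By (F2), $\mathcal T_K^{\chi_\lambda}$ has degree $2\deg\Delta_K-2$ and leading coefficient $c^2$. Let $\psi$ be the highest coefficient of $\mathcal T_K^\chi$ that does not vanish identically on $C$. Outside the finite set $\psi^{-1}(0)$, the degree is at least $2\deg\Delta_K-2$. With (F1), this proves (2).

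Moreover $\psi(\chi_\lambda)\in\{0,c^2\}$. If $c\ne\pm1$, then $\psi\not\equiv1$. The monic characters then lie in the finite set $\psi^{-1}(\{0,1\})$, which proves (1).

An alternating knot has $\deg\Delta_K=2g(K)$, and is fibered exactly when $c=\pm1$ [Cr, Mu]. This gives the last assertion. ∎

## 3. Proof of Theorem C

Our knots have a symmetry of order three. It splits the twisted Alexander module into three summands, as in the work of Murasugi and of Hillman–Livingston–Naik on periodic knots. The idea is to bound different summands using different Seifert surfaces.

Let $J\cup A\subset S^3$ be a two-component link with $A$ unknotted and $3\nmid\operatorname{lk}(J,A)$. The triple cyclic cover of $S^3$ branched along $A$ is $S^3$. The preimage of $J$ is a knot $K$, which we call the *lift* of $J$.

Let $\mathcal O$ be the orbifold $E(J)$ with $A$ singular of order $3$. Its group is $\Gamma=\pi_K\rtimes\langle a\rangle$, where $a$ is a meridian of $A$ and $a^3=1$. Put $\omega=e^{2\pi i/3}$. Let $\varepsilon:\Gamma\to\langle\omega\rangle$ be the character with kernel $\pi_K$ and $\varepsilon(a)=\omega$.

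We will twice use the following count. Suppose $G$ is a free product of $f$ infinite cyclic groups and of groups $\langle y_i\rangle$ of order $3$. A cocycle $z\in Z^1(G;W)$ can be prescribed freely on the generators, subject only to $z(y_i)\in\ker(1+y_i+y_i^2)=\operatorname{im}(y_i-1)$. Hence
$$\dim Z^1(G;W)=f\dim W+\sum_i\operatorname{rank}(y_i-1).\tag{1}$$

### 3.1 An upper bound for the degree

Call $\rho:\pi_K\to SL_2(\mathbb C)$ *symmetric* if it extends to a representation $\Gamma\to SL_2(\mathbb C)$ with $\rho(a)\ne I$. Then $\rho(a)$ has eigenvalues $\omega^{\pm1}$.

**Lemma 3.1.** *For $i=1,2$, let $S_i$ be a connected Seifert surface for $J$ of genus $h_i$ that meets $A$ transversely in $m_i$ points. If $\chi$ is the character of an irreducible symmetric representation, then*
$$\deg\mathcal T_K^\chi\le 2(4h_1+m_1)+(4h_2+2m_2).$$

*Proof.* Let $V=\mathbb C^2$ be the representation and $Y$ the infinite cyclic cover of $E(K)$. We may assume $\mathcal T_K^\chi\ne0$. Then $H_1(Y;V)$ is finite-dimensional, and $\deg\mathcal T_K^\chi=\dim H_1(Y;V)-\dim H_0(Y;V)$ [FK1].

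The preimage $\widetilde S_i$ of $S_i$ is a connected Seifert surface for $K$. A lift of it separates $Y$ into two halves $Y_\pm$. The group $H_1(Y;V)$ is carried by a compact set, which can be translated into either half. So both maps $H_1(Y_\pm;V)\to H_1(Y;V)$ are onto. By Mayer–Vietoris, $H_1(\widetilde S_i;V)\to H_1(Y;V)$ is onto (compare [AD, §3]). Since $V$ is self-dual, the restriction
$$H^1(\pi_1Y;V)\to H^1(\pi_1\widetilde S_i;V)\tag{2}$$
is injective.

Let $\Gamma'$ be the kernel of $\operatorname{lk}(\cdot,J):\Gamma\to\mathbb Z$. Let $\Gamma_i$ be the orbifold group of $S_i$, which maps to $\Gamma'$. The kernels of $\varepsilon$ on $\Gamma'$ and $\Gamma_i$ are $\pi_1Y$ and $\pi_1\widetilde S_i$, both of index three. By Shapiro's lemma, (2) is the direct sum of the maps
$$H^1(\Gamma';V\otimes\varepsilon^j)\to H^1(\Gamma_i;V\otimes\varepsilon^j),\qquad j=0,1,2.$$
So each of these maps is injective, for both values of $i$.

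The group $\Gamma_i$ is a free product of $2h_i$ copies of $\mathbb Z$ and $m_i$ copies of $\mathbb Z/3$. The finite factors map to conjugates of $\langle a\rangle$. On $V\otimes\varepsilon^j$, the element $a$ has eigenvalues $\omega^{j\pm1}$. Thus $a-1$ has rank $2$ for $j=0$ and rank $1$ for $j=1,2$. Apply (1), using $S_2$ for $j=0$ and $S_1$ for $j=1,2$, and add the three bounds. ∎

### 3.2 A six-string tangle

Let $B=[-4,4]\times[0,4]\times[-2,2]$, with coordinates $(s_1,s_2,s_3)$ and $s_3$ vertical. For $i=1,2,3$, take the polygonal *lower arc*
$$(-3,i,-2)\to(-3,i,-1)\to(3,i,-1)\to(3,i,-2),$$
and its reflection in the plane $s_3=0$, the *upper arc*. Four strands pass through each of the rectangles
$$R_-=\{-1\}\times[\tfrac12,\tfrac52]\times[-\tfrac32,\tfrac32],\qquad R_+=\{1\}\times[\tfrac32,\tfrac72]\times[-\tfrac32,\tfrac32].$$
Insert a full twist in the four strands at each rectangle, and call the resulting tangle $\Theta$. It is a pure braid running in the $s_1$-direction, with its ends bent up or down. So $(B,\Theta)$ is homeomorphic, as a pair, to a trivial tangle.

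**A surface missing $\Theta$.** Before twisting, the disc $s_3=0$ misses the six arcs and meets each circle $\partial R_\pm$ twice. Tube it along the upper halves of these two circles. The result is an orientable surface of genus two that misses the arcs and the circles. The twists are homeomorphisms of the exterior of the circles that fix $\partial B$. Hence:

$(*)$ *The equator $\partial B\cap\{s_3=0\}$ bounds a surface of genus two in $B\setminus\Theta$.*

**The group.** The group $\pi_1(B\setminus\Theta)$ is that of the cross-section $s_1=0$, which is punctured at the six points $(s_2,s_3)=(i,\pm1)$. Base loops on the bottom edge of this cross-section.

Let $x_i$ go straight up and clockwise around $(i,-1)$. Let $c_i$ go straight up and clockwise around the column $\{i\}\times[-1,1]$. Put $y_i=x_i^{-1}c_i$. Then the $x_i$ and $y_i$ are meridians and form a free basis.

Passing through $R_-$ acts by a Dehn twist about the curve enclosing columns 1 and 2. Passing through $R_+$ acts by a Dehn twist about the curve enclosing columns 2 and 3. So the six standard generators of the punctured bottom face of $B$ map to
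$$g_-x_1g_-^{-1},\quad g_-x_2g_-^{-1},\quad x_3,\qquad x_1,\quad g_+x_2g_+^{-1},\quad g_+x_3g_+^{-1}.\tag{3}$$
Here $g_-=(x_1y_1x_2y_2)^{\pm1}$ and $g_+=(x_2y_2x_3y_3)^{\pm1}$. The signs depend on the handedness of the twists and play no role.

### 3.3 A periodic knot of known genus

Let $J_0$ be an unknot, with complement fibered by discs $D_\theta$, $\theta\in S^1$. Place $N$ copies of $(B,\Theta)$ side by side between two nearby pages, with $s_3$ increasing with $\theta$. Their union is a ball containing a trivial tangle with $3N$ lower and $3N$ upper arcs.

These arcs are simultaneously parallel to disjoint arcs on the boundary sphere. The latter can be joined into a simple closed curve on the sphere in any cyclic order. So we can close up the tangle outside the ball to an **unknot** $A$ along which lower and upper arcs alternate.

Each closing arc joins the top of the ball to the bottom. Direct it that way. Apply Alexander's braiding procedure to these directed arcs, keeping the ball fixed, so that $\theta$ increases strictly along each of them. This is an isotopy of $A$ in $S^3$, which may cross $J_0$. A Markov stabilization of one closing arc changes $\operatorname{lk}(J_0,A)$ by $\pm1$, so we may assume $3\nmid\operatorname{lk}(J_0,A)$.

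Let $S_1$ be a page just below the ball. Cutting $(E(J_0),A)$ along $S_1$ gives, up to homeomorphism, $D^2\times I$ containing $N$ copies of $\Theta$ side by side and some number $k$ of vertical arcs. Let $S_2$ be the middle page, modified in each box as in $(*)$. The two surfaces have disjoint interiors, and
$$(h_1,m_1)=(0,\,6N+k),\qquad (h_2,m_2)=(2N,\,k).\tag{4}$$

**Lemma 3.2.** *The lift $K_0$ of $J_0$ has genus $6N+k-1$.*

*Proof.* Put $m=6N+k$. The preimage $\widetilde S_1$ has Euler characteristic $3-2m$, hence genus $m-1$. We show that this is minimal.

Let $M$ be the sutured manifold obtained by cutting $E(K_0)$ along $\widetilde S_1$, and let $R\subset\partial M$ be the bottom copy of $\widetilde S_1$. As a branched cover of a ball along a trivial tangle, $M$ is a handlebody.

We use a criterion of Friedl and Kim ([FK2]; see also [AD, §3]). A connected, irreducible, balanced sutured manifold with $H^1(M,R;W)=0$ for some unitary representation $W\neq0$ is taut. A Seifert surface whose complementary sutured manifold is taut has minimal genus [Ga]. So it suffices to find such a $W$.

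Let $G$ and $H$ be the orbifold groups of $D^2\times I$ and of its bottom disc. Each is a free product of $m$ copies of $\mathbb Z/3$. The map $H\to G$ is the free product of $N$ copies of the map (3) and $k$ identity maps. The kernels of $\varepsilon$ on $G$ and $H$ are $\pi_1M$ and $\pi_1R$.

Consider the representations $G\to U(3)$ in which each of the $m$ generators has eigenvalues $1,\omega,\omega^2$. They form a connected real-analytic manifold, a product of flag manifolds. Write $L(x)=\ker(x-1)$, a line, and $U(y)=\operatorname{im}(y-1)$, a plane. In each box impose the conditions:

* (i) $L(x_1)$, $L(x_2)$, $L(x_3)$ are linearly independent;
* (ii) $U(y_2)\cap x_2^{-1}U(y_1)\cap y_2x_3U(y_3)=0$.

Each condition fails only on a proper analytic subset, because the generators can be chosen independently. Tensoring with $\varepsilon$ is an analytic automorphism of this manifold. So we can choose $W$ such that all three representations $W_j=W\otimes\varepsilon^j$ satisfy (i) and (ii) in every box.

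We claim that $Z^1(G;W_j)\to Z^1(H;W_j)$ is injective. Let $z$ be in the kernel. It vanishes on the meridians of the vertical arcs. Fix a box, and consider the affine action $g*w=gw+z(g)$. The six elements (3) fix the origin.

Put $w_\pm=g_\pm^{-1}*0$. By (3):

* $x_1$ fixes $0$ and $w_-$, so $w_-\in L(x_1)$;
* $x_3$ fixes $0$ and $w_+$, so $w_+\in L(x_3)$;
* $x_2$ fixes $w_-$ and $w_+$, so $w_+-w_-\in L(x_2)$.

By (i), $w_-=w_+=0$. Hence $z$ vanishes on $x_1,x_2,x_3,g_-,g_+$. The equations $z(g_\pm)=0$ now read
$$z(y_1)+y_1x_2\,z(y_2)=0,\qquad z(y_2)+y_2x_3\,z(y_3)=0.$$
Since $z(y_i)\in U(y_i)$, and $U(y_1)$ is $y_1$-invariant, $z(y_2)$ lies in the intersection in (ii). So all $z(y_i)$ vanish, which proves the claim.

By (1), both cocycle spaces have dimension $2m$, so the restriction is an isomorphism. The groups $H^0$ and $H^1$ are the kernel and cokernel of the coboundary $W_j\to Z^1$. Therefore $H^i(G;W_j)\to H^i(H;W_j)$ is an isomorphism for $i=0,1$. Summing over $j$ and using Shapiro's lemma, so is $H^i(M;W)\to H^i(R;W)$. Thus $H^1(M,R;W)=0$. ∎

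### 3.4 Making the link hyperbolic

We now change $J_0$, keeping $A$ fixed, at a cost that does not depend on $N$.

A compact orientable 3-manifold with nonempty boundary is *excellent* if it is not a ball and is irreducible, boundary-irreducible, atoroidal and anannular. By Thurston's theorem, an excellent link exterior is hyperbolic. We use three known results.

**(E1)** In a compact connected orientable 3-manifold without boundary spheres, every proper arc is homotopic rel endpoints to an arc with excellent exterior [My, Theorem 1.1].

**(E2)** Glue excellent manifolds along boundary subsurfaces whose components have negative Euler characteristic. If these subsurfaces and their complements in the boundary are incompressible, the result is excellent [My, Lemma 2.1]. The incompressibility is automatic if no component of the subsurfaces or of their complements is a disc.

**(E3)** Let $(B^3,\tau_0)$ be the trivial two-string tangle. There is a two-string tangle $\tau$ with excellent exterior, together with a map $(B^3,\tau)\to(B^3,\tau_0)$. This map is the identity on $\partial B^3$, is a homeomorphism of tubular neighborhoods of the strings, and sends exterior to exterior. This is a case of Kawauchi's imitation theorem [Ka].

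**Lemma 3.3.** *There is a constant $c_0$, independent of $N$, and a knot $J\subset S^3\setminus A$ such that:*

1. *$J\cup A$ is hyperbolic and $\operatorname{lk}(J,A)=\operatorname{lk}(J_0,A)$;*
2. *for $i=1,2$, $J$ has a connected Seifert surface of genus at most $h_i+c_0$ that meets $A$ in $m_i$ points, with $h_i,m_i$ as in (4);*
3. *the lift $K$ of $J$ satisfies $g(K)\ge g(K_0)$.*

*Proof.* The punctured surfaces $S_1$ and $S_2$ cut the exterior of $J_0\cup A$ into two connected pieces, neither with a boundary sphere. Fix an interior point of the punctured $S_1$. In each piece, use (E1) to join this point to $\partial E(J_0)$ by an arc with excellent exterior. The union $\gamma$ of the two arcs crosses $S_1$ once and misses $S_2$.

The exterior of $\gamma$ in the link exterior is excellent by (E2). Indeed, the gluing surfaces have negative Euler characteristic, and their complements consist of annuli and pairs of pants.

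Extend $\gamma$ radially to two distinct points of $J_0$, and let $B'$ be a small regular neighborhood of the extended arc. This ball misses $A$ and meets $J_0$ in a trivial two-string tangle $\tau_0$. Up to homeomorphism there are only finitely many oriented models for $(B',\tau_0,S_1\cap B',S_2\cap B')$. Each surface meets $B'$ in two half-discs, and $S_1$ also meets it in one meridian disc of $\gamma$.

Fix once and for all a tangle $\tau$ as in (E3) for each model. Let $J$ be obtained from $J_0$ by replacing $\tau_0$ with $\tau$.

(1) The exterior of $J\cup A$ is a union of two excellent manifolds along a four-holed sphere. The complementary boundary pieces are annuli and a torus. So it is excellent by (E2). The linking number is unchanged because the ball $B'$ misses $A$.

(2) Consider the class in $H^1(B'\setminus\tau;\mathbb Z)$ that sends each oriented meridian to $1$. Its restriction to the four-holed sphere is dual to $S_i\cap\partial B'$. By transversality, $\tau\cup(S_i\cap\partial B')$ bounds an oriented surface in $B'$. Choose one without closed components for each model, and substitute it for $S_i\cap B'$. The genus increases by a bounded amount, and the intersections with $A$ do not change.

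(3) The ball $B'$ lifts to three disjoint balls. Use the map of (E3) in each of them and the identity elsewhere. This gives a proper degree-one map $E(K)\to E(K_0)$. Gabai's theorem that singular genus equals embedded genus [Ga, §6] then gives $g(K)\ge g(K_0)$. ∎

### 3.5 Conclusion

Let $J$ and $K$ be as in Lemma 3.3.

**The knot $K$ is hyperbolic.** A sphere meets $A$ in an even number of points. So $\mathcal O$ has no bad 2-suborbifolds, and its closed spherical and Euclidean 2-suborbifolds are spheres, spheres with two cone points, and tori missing $A$. Since $J\cup A$ is hyperbolic, none of these is essential. Also $\mathcal O$ is not Seifert fibered, since a singular circle of order $3$ would be a fiber and the link exterior would be Seifert fibered.

As $\mathcal O$ has a torus boundary, the orbifold theorem [BP] shows that it is hyperbolic. Thus $\Gamma$ is a lattice in $PSL_2(\mathbb C)$, and $K$ is hyperbolic.

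**Characters near the holonomy are symmetric.** Let $\rho_0:\pi_K\to SL_2(\mathbb C)$ be a lift of the holonomy, with character $\chi_{\rm hol}$. Let $\sigma$ be the automorphism of $\pi_K$ given by conjugation by $a$. It sends $\mu$ to a conjugate of $\mu$ in $\pi_K$.

Since the holonomy extends to $\Gamma$, the representation $\rho_0\circ\sigma$ is conjugate to $\rho_0$ up to a sign character. That sign character is trivial, because $\operatorname{tr}\rho_0(\sigma\mu)=\operatorname{tr}\rho_0(\mu)=\pm2$. So $\sigma$ fixes $\chi_{\rm hol}$.

By Thurston's theorem, the trace of $\mu$ is a local coordinate on $X(K)$ at $\chi_{\rm hol}$ [BP, Appendix B]. This function is $\sigma$-invariant, so $\sigma$ fixes every character near $\chi_{\rm hol}$.

Such a character comes from an irreducible $\rho$ near $\rho_0$. Hence $\rho\circ\sigma=Q\rho Q^{-1}$ for some $Q\in SL_2(\mathbb C)$. Schur's lemma gives $Q^3=\pm I$, and after changing the sign of $Q$ we have $Q^3=I$. Since $a$ does not centralize the lattice $\pi_K$, we have $\rho_0\circ\sigma\ne\rho_0$. So $\rho\circ\sigma\ne\rho$ and $Q\ne I$. Setting $\rho(a)=Q$ shows that $\rho$ is symmetric.

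**The estimate.** For $\chi$ near $\chi_{\rm hol}$, Lemmas 3.1 and 3.3 give
$$\deg\mathcal T_K^\chi\le2(4c_0+6N+k)+4(2N+c_0)+2k=20N+4k+12c_0.$$
By (F1), a coefficient that vanishes near $\chi_{\rm hol}$ vanishes on the whole canonical component. So the bound holds on that component.

Lemmas 3.2 and 3.3 give $4g(K)-2\ge24N+4k-6$. Therefore
$$4g(K)-2-\deg\mathcal T_K^\chi\ \ge\ 4N-12c_0-6.$$
The right side exceeds $r$ when $N$ is large. ∎

## 4. Proof of Proposition D

Let $K$ be the untwisted Whitehead double of the trefoil. It is nontrivial and $\Delta_K=1$, so it is not fibered. By (F3), its nonabelian representations are all irreducible.

Write $E(K)=E_1\cup E_2$, where $E_1$ is the Whitehead link exterior and $E_2$ is the trefoil exterior. The group of the common torus is generated by the trefoil's meridian $\mu'$ and its regular fiber $h$. The element $h$ is central in $\pi_1E_2$.

Let $\rho$ be irreducible. If $\rho|_{E_2}$ were abelian, $\rho$ would factor through the group of the untwisted double of the unknot, which is $\mathbb Z$. If $\rho|_{E_1}$ were abelian, it would kill $\mu'$, which is null-homologous in $E_1$, and $\rho|_{E_2}$ would be trivial. So both restrictions are nonabelian and have centralizer $\{\pm I\}$. In particular, $\rho(h)=\pm I$ and $\rho(\mu')\ne\pm I$.

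We deform $\rho$ in two ways.

*Keeping the trace of $\mu$ fixed.* Conjugate $\rho|_{E_2}$ by the centralizer of $\rho(\mu')$, leaving $\rho|_{E_1}$ unchanged. Two of the resulting representations are conjugate only if the conjugating elements agree up to sign. So $\chi_\rho$ lies on an irreducible curve on which the trace of $\mu$ is constant.

*Changing the trace of $\mu$.* By Riley [Ri], the nonabelian representations of a 2-bridge knot group are parametrized up to conjugacy by an equation $\phi(s,y)=0$. Here $s$ is a meridian eigenvalue and $\phi$ has leading coefficient $\pm1$ in $y$. So each such representation can be perturbed to have any nearby meridian trace.

Filling $E_1$ along $h$ gives the exterior of a twist knot. After multiplication by a sign character, $\rho|_{E_1}$ factors through the group of this twist knot. So we can perturb $\rho|_{E_1}$ to change the trace of $\mu$ while keeping $\rho(h)$ fixed. Applying Riley's description to the trefoil, and then conjugating, we can perturb $\rho|_{E_2}$ to match the new value of $\mu'$. Its value on $h$ stays the same, by continuity. Thus there are characters arbitrarily near $\chi_\rho$ with a different trace of $\mu$.

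Suppose $C$ were a curve component of $X^{\rm nab}(K)$. Choose $\chi_\rho\in C$ lying on no other component. The first deformation shows that the trace of $\mu$ is constant on $C$, and the second shows that it is not. ∎

## References

[AD] I. Agol, N. Dunfield, *Certifying the Thurston norm via SL(2,C)-twisted homology*, arXiv:1501.02136.

[BP] M. Boileau, J. Porti, *Geometrization of 3-orbifolds of cyclic type*, Astérisque 272 (2001).

[CCGLS] D. Cooper, M. Culler, H. Gillet, D. Long, P. Shalen, *Plane curves associated to character varieties of 3-manifolds*, Invent. Math. 118 (1994).

[Cr] R. Crowell, *Genus of alternating link types*, Ann. of Math. 69 (1959).

[DFJ] N. Dunfield, S. Friedl, N. Jackson, *Twisted Alexander polynomials of hyperbolic knots*, Exp. Math. 21 (2012).

[FK1] S. Friedl, T. Kim, *The Thurston norm, fibered manifolds and twisted Alexander polynomials*, Topology 45 (2006).

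[FK2] S. Friedl, T. Kim, *Taut sutured manifolds and twisted homology*, Math. Res. Lett. 20 (2013).

[FrK] C. Frohman, E. Klassen, *Deforming representations of knot groups in SU(2)*, Comment. Math. Helv. 66 (1991).

[Ga] D. Gabai, *Foliations and the topology of 3-manifolds*, J. Differential Geom. 18 (1983).

[GKM] H. Goda, T. Kitano, T. Morifuji, *Reidemeister torsion, twisted Alexander polynomial and fibered knots*, Comment. Math. Helv. 80 (2005).

[He] C. Herald, *Existence of irreducible representations for knot complements with nonconstant equivariant signature*, Math. Ann. 309 (1997).

[HK] M. Heusener, J. Kroll, *Deforming abelian SU(2)-representations of knot groups*, Comment. Math. Helv. 73 (1998).

[HP] M. Heusener, J. Porti, *Deformations of reducible representations of 3-manifold groups into PSL₂(C)*, Algebr. Geom. Topol. 5 (2005).

[HPS] M. Heusener, J. Porti, E. Suárez Peiró, *Deformations of reducible representations of 3-manifold groups into SL₂(C)*, J. Reine Angew. Math. 530 (2001).

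[Ka] A. Kawauchi, *Almost identical imitations of (3,1)-dimensional manifold pairs*, Osaka J. Math. 26 (1989).

[KKM] T. Kim, T. Kitayama, T. Morifuji, *Twisted Alexander polynomials on curves in character varieties of knot groups*, arXiv:1301.1447.

[KM] T. Kim, T. Morifuji, *Twisted Alexander polynomials and character varieties of 2-bridge knot groups*, arXiv:1006.4285.

[KM2] T. Kim, T. Morifuji, *Quantitative finiteness of monic characters of knots*, arXiv:2609.36772.

[Li] Y. Liu, *Deforming abelian elliptic SL(2,R)-representations of knot groups*, arXiv:2510.19748.

[Mu] K. Murasugi, *On the genus of the alternating knot I, II*, J. Math. Soc. Japan 10 (1958); *On a certain subgroup of the group of an alternating link*, Amer. J. Math. 85 (1963).

[My] R. Myers, *Excellent 1-manifolds in compact 3-manifolds*, Topology Appl. 49 (1993).

[Ri] R. Riley, *Nonabelian representations of 2-bridge knot groups*, Quart. J. Math. Oxford 35 (1984).
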